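\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\prf}{\noindent{\bf Proof.\ }}
\newcommand{\prfe}{\hspace*{\fill} $\Box$

\smallskip \noindent}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\fn}{\mathring{f}}
\newcommand{\e}{\varepsilon}
\newcommand{\hr}{\hat{\rho}}
\newcommand{\hj}{\hat{\jmath}}
\newcommand{\hp}{\hat{p}}
\newcommand{\hq}{\hat{q}}
\newcommand{\meas}{\mathrm{meas}}

\begin{document}
\title{Global weak solutions of the spherically symmetric
Vlasov-Einstein system for arbitrary data of finite mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the initial value problem for a self-gravitating collisionless gas
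in spherically symmetric, asymptotically flat space-times. Every phase space
density with finite ADM mass and without trapped spheres is shown to launch a
weak solution which is global in Schwarzschild time. No smallness, boundedness,
or support condition is needed. The solution conserves the ADM mass and all
Casimir functionals, and almost every particle follows a geodesic which never
reaches the centre. For smooth data it coincides with the classical solution
as long as the latter exists.
\end{abstract}

\section{Introduction}

A galaxy or a star cluster is commonly modelled as a gas of particles which
never collide and feel only the gravitational field which they generate
together. In general relativity this leads to the Vlasov-Einstein system,
which is surveyed in \cite{A3}. We take particles of unit rest mass in a
spherically symmetric space-time with metric
\[
ds^2=-e^{2\mu(t,r)}dt^2+e^{2\lambda(t,r)}dr^2
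+r^2(d\theta^2+\sin^2\theta\,d\phi^2).
\]
Let $x\in\R^3$ be the position, $r=|x|$, let $v\in\R^3$ be the momentum in the
orthonormal frame used in \cite{RR}, and put $E=\sqrt{1+|v|^2}$. The density
$f=f(t,x,v)\geq 0$ is invariant under simultaneous rotations of $x$ and $v$,
and the system is
\begin{equation}\label{v}
\partial_t f+e^{\mu-\lambda}\frac{v}{E}\cdot\partial_x f
-\Bigl(\dot\lambda\,\frac{x\cdot v}{r}+e^{\mu-\lambda}\mu'E\Bigr)
\frac{x}{r}\cdot\partial_v f=0,
\end{equation}
\begin{align}
e^{-2\lambda}(2r\lambda'-1)+1&=8\pi r^2\rho,\label{f1}\\
e^{-2\lambda}(2r\mu'+1)-1&=8\pi r^2p,\label{f2}\\
\dot\lambda&=-4\pi re^{\mu+\lambda}\jmath,\label{f3}\\
\partial_r(e^{\mu-\lambda}\mu')-\partial_t(e^{\lambda-\mu}\dot\lambda)
&=e^{\mu+\lambda}\Bigl(4\pi(\rho-p+2q)-\frac{2m}{r^3}\Bigr).\label{f4}
\end{align}
A dot stands for $\partial_t$ and a prime for $\partial_r$. The source terms are
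\[
\rho=\int Ef\,dv,\qquad \jmath=\int\frac{x\cdot v}{r}f\,dv,
\]
\[
p=\int\Bigl(\frac{x\cdot v}{r}\Bigr)^2f\,\frac{dv}{E},\qquad
q=\frac12\int\frac{|x\times v|^2}{r^2}f\,\frac{dv}{E},
\]
and $m(t,r)=4\pi\int_0^rs^2\rho(t,s)\,ds$. Equation (\ref{f4}) is the angular
field equation in divergence form. The boundary conditions are that $\mu$
vanishes at infinity and that there is no point mass at the centre, i.e.,
$e^{-2\lambda}=1-2m/r$. We call a spherically symmetric datum $\fn\geq0$
\emph{regular} if $\fn\in C^1_c(\R^6)$ and $2m(r)<r$ for all $r>0$.

Rein and Rendall \cite{RR} proved that a regular datum launches a unique local
classical solution, which is global if the datum is small. For large data,
Rein, Rendall, and Schaeffer \cite{RRS} showed that a first singularity can
only form at the centre. Andr\'easson \cite{A1,A2} improved the estimates away
from the centre and ruled out singularities under further hypotheses on the
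solution. Global solutions are also known for special large data which
collapse to black holes \cite{AKR}. To our knowledge the literature does not
decide whether classical solutions can break down in finite Schwarzschild
time, and it contains no global existence theorem for general data in any
weaker sense. In this respect the system has lagged behind its relatives.
Global weak solutions have long been available for the Vlasov-Poisson
\cite{Ar}, Vlasov-Maxwell \cite{DL1}, and Nordstr\"om-Vlasov \cite{CR} systems.
For the spherically symmetric Einstein equations with a scalar field,
Christodoulou constructed global generalized solutions and showed that they
extend the classical ones \cite{C1,C2}.

We prove such a theorem for the Vlasov-Einstein system. It covers every
measurable $\fn\geq0$ for which the ADM mass is finite and $2m<r$. These are the
conditions needed to define the initial metric. The solution is continuous in
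time with respect to the norm given by the mass, it is a strong limit of
classical solutions, and it is transported by a geodesic flow.

There are three obstacles. The first is that $\jmath$ and $p$ enter the force
term in (\ref{v}) without being integrated. For data of finite mass the force
is therefore merely locally integrable, and no theory of flows applies to it.
We overcome this with the idea on which Rein and Rodewis based their
convergence proof for a particle-in-cell scheme
\cite[Lemma~3.12 and Section~4]{RRo}. They observed that the un-integrated
action of one particle on another contains their relative radial velocity as a
factor. Up to harmless terms it is thus the time derivative of a function
which records which of the two particles lies further out, and it can be
integrated by parts. We sum this primitive over all the matter and absorb it
into the momentum variable. In the new variable the characteristic system has
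continuous coefficients with one integrable derivative in $r$. The
continuum identity behind this step was used by Andr\'easson \cite{A1,A2}, in
the form of Green's formula, to bound momenta away from the centre. Here it
serves to make the characteristic flows compact, through the logarithmic
functional of Crippa and De~Lellis \cite{CD}, used in the borderline case
$W^{1,1}$ as in \cite{BC,J}.

The second obstacle is that the conserved mass controls the $L^1$ norm of
$\rho$ and no higher moment, cf.\ \cite[Section~2.4]{R}. Particles which pass
close to a singular centre might gain arbitrarily large momenta, and a finite
part of the mass might be lost to null dust in the limit. Lemma~\ref{centre}
excludes this. It shows that the particles which come very close to the centre
during a given time interval carry little mass throughout this interval. This
is our main new estimate. It combines an integral bound from \cite{A1}, a sign
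property used in \cite{AKR}, and the device of following a particle back to its
last turning point, which is familiar from the Vlasov-Poisson system \cite{H}.

The third obstacle is the need for approximate solutions which retain all this
structure. We use exact ones. Adding a thin shell of very small mass close to
its Schwarzschild radius keeps all the matter away from the centre for any
prescribed time.

Section~2 defines weak solutions and states the main result. Section~3 derives
it from a compactness theorem, which is proven by a chain of lemmas.
Section~4 treats uniqueness: a weak solution which obeys the conservation
laws agrees with the classical one, and generic data launch only one solution
which is a limit of classical ones.

We close with a few more references. Without symmetry, global solutions near
Minkowski space are obtained in \cite{FJS,LT}. An extension principle away
from the centre in double null coordinates is proven in \cite{DR}, and
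matter on bounded orbits around a black hole is studied in \cite{E}.
For massless particles, \cite{M} gives Cauchy stability of anti-de~Sitter space
in a scale invariant norm, and \cite{RV} constructs special measure valued
solutions which become singular. Renormalized solutions of transport equations
go back to \cite{DL2}; their Lagrangian structure for the Vlasov-Poisson system
is established in \cite{ACF}.

\section{Global weak solutions---main result}

We use the variables $w=x\cdot v/r$ and $L=|x\times v|^2$ and write
\[
z=(r,w,L)\in\Omega:=\,]0,\infty[\,\times\R\times\,]0,\infty[,\qquad
dz:=4\pi^2\,dr\,dw\,dL .
\]
For symmetric integrands $dz=dx\,dv$. Moreover,
\[
E=\sqrt{1+w^2+L/r^2},\qquad u:=w/E\in\,]-1,1[ .
\]
With $\langle\psi\rangle:=4\pi^2\iint\psi f\,dw\,dL$, the source terms
multiplied by $4\pi r^2$ become
\[
\hr=\langle E\rangle,\quad \hj=\langle Eu\rangle,\quad
\hp=\langle Eu^2\rangle,\quad \hq=\langle L/(2r^2E)\rangle .
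\]
Each of them is bounded in modulus by $\hr=m'$. Let $\X$ be the Banach space of
measurable functions on $\Omega$ for which
\[
\|f\|:=\int_\Omega E\,|f|\,dz
\]
is finite. For $f\geq0$ this norm is the ADM mass. Our set of states is
\[
\D:=\{f\in\X\mid f\geq0,\ 2m(r)<r\ \mbox{for all}\ r>0\},
\]
with the metric of $\X$. For $f\in\D$ we solve (\ref{f1}), (\ref{f2}) by
\begin{equation}\label{metric}
e^{-2\lambda}=1-\frac{2m}{r},\qquad
\mu(r)=-\int_r^\infty e^{2\lambda}\Bigl(\frac{m}{s^2}+\frac{\hp}{s}\Bigr)ds .
\end{equation}
Both functions are locally absolutely continuous on $]0,\infty[$ and bounded on
every interval $[\e,\infty[$, $\e>0$. We abbreviate
\[
a:=e^{\mu-\lambda},\qquad b:=e^{\mu+\lambda}.
\]
The following facts are known, cf.\ \cite[Lemma~1]{A2}.

\begin{lemma}\label{hardy}
For $f\in\D$ the function $\mu$ is non-decreasing, $\lambda\geq0$, $b\leq1$,
$a\leq e^{-2\lambda}$, and
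\[
\int_0^\infty e^{\mu+3\lambda}\,\frac{\hr}{r}\,dr\leq1,\qquad
\int_0^\infty e^\mu\mu'\,dr\leq1 .
\]
\end{lemma}
\prf
We have $\mu'\geq0$ and $b'=be^{2\lambda}(\hr+\hp)/r\geq0$. The positive
functions $e^\mu$ and $b$ tend to $1$ at infinity, so the integrals of their
derivatives are at most $1$.
\prfe

Once the field equations are inserted, the characteristic system of (\ref{v}),
which is the geodesic equation in coordinate time, reads
\begin{equation}\label{char}
\dot r=au,\qquad \dot w=G+\frac{aL}{r^3E},\qquad \dot L=0,
\end{equation}
where
\begin{equation}\label{Gdef}
G:=\frac{bE}{r}\Bigl(\hj u-\hp-\frac mr\Bigr)
=E\Bigl(\frac{b}{r}\,\hj u-a\mu'\Bigr).
\end{equation}
Let $D_t:=\partial_t+au\,\partial_r+(G+aL/(r^3E))\,\partial_w$ denote the
derivative along characteristics. From (\ref{f1}) and (\ref{f3}) we get
\begin{equation}\label{Dt}
\dot m=-a\hj,\qquad
D_t\lambda=\frac br\Bigl(u\hr-\hj-u\,\frac mr\Bigr),\qquad D_tE=uG .
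\end{equation}

We take the following from \cite{RR}, in particular from Theorems~3.1 and 3.2
there. A regular datum launches a unique \emph{regular solution} on a maximal
interval $[0,T^*[$. The functions $f$, $\lambda$, $\mu$, $\dot\lambda$, $\mu'$
are $C^1$, the support of $f(t)$ is bounded locally uniformly in $t$,
equations (\ref{v})--(\ref{f4}) hold, and $\|f(t)\|$ is constant. If
$T^*<\infty$, then $E$ is unbounded on the supports of $f(t)$, $t<T^*$.
For a regular solution let
\[
Z(s,t,z)=(R(s,t,z),W(s,t,z),L)
\]
be the solution of (\ref{char}) with $Z(t,t,z)=z$. Then
$f(t,z)=\fn(Z(0,t,z))$, and $Z(s,t,\cdot)$ is a diffeomorphism of $\Omega$
which sends the measure $e^{\lambda(t)}dz$ to $e^{\lambda(s)}dz$, cf.\
\cite[Lemma~2.1]{RRo}.

Let $I=[0,T]$ or $I=[0,\infty[$. If $f\in C(I;\D)$, then $\lambda$ and $\mu$
are continuous on $I\times\,]0,\infty[$ and $G$ is locally integrable. Hence
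the following definition makes sense.

\begin{definition}\label{weak}
A function $f\in C(I;\D)$, with the metric given by (\ref{metric}), is a
\emph{weak solution} if (\ref{f3}) and (\ref{f4}) hold in the sense of
distributions for $r>0$, and if
\begin{equation}\label{ren}
\int_I\int_\Omega e^\lambda\,\Phi(f)\,D_t\varphi\,dz\,dt=0
\end{equation}
for all bounded continuous $\Phi:\R\to\R$ and all $C^1$ functions $\varphi$
with compact support in the interior of $I\times\Omega$. The solution is
\emph{conservative} if the mass $\|f(t)\|$ and the Casimir functionals
\[
\int_\Omega e^{\lambda(t)}\Phi(f(t))\,dz\in[0,\infty],\qquad
\Phi\geq0\ \mbox{Borel},\ \Phi(0)=0,
\]
do not depend on $t$.
\end{definition}

Regular solutions are conservative weak solutions. Our main result is this:

\begin{theorem}\label{main}
For every $\fn\in\D$ there exists a conservative weak solution $f$ on
$[0,\infty[$ with $f(0)=\fn$ which has the following properties.
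\begin{itemize}
\item[(a)]
For almost every $z\in\Omega$ with $\fn(z)>0$ there is a locally absolutely
continuous solution $Z(\cdot,z):[0,\infty[\,\to\Omega$ of (\ref{char}) with
$Z(0,z)=z$. For every $t\geq0$ the map $Z(t,\cdot)$ sends the measure
$e^{\lambda(0)}\fn\,dz$ to $e^{\lambda(t)}f(t)\,dz$, and
$f(t,Z(t,z))=\fn(z)$ for almost all these $z$.
\item[(b)]
For every $T>0$, $f$ is a limit in $C([0,T];\X)$ of regular solutions.
\item[(c)]
If $\fn$ is regular, then $f$ equals the regular solution on the maximal
existence interval of the latter.
\end{itemize}
\end{theorem}

In particular, a regular solution which breaks down at a time $T^*<\infty$
converges in $\X$ as $t\to T^*$ to a state in $\D$, and it can be continued for
all later times without loss of mass or particles.

\smallskip
{\bf Remark.}
Suppose that $\fn$ is bounded and that the particle number
$\int e^{\lambda(0)}\fn\,dz$ is finite, as is the case for regular data. Both
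properties persist, and (\ref{ren}) holds with $f$ in place of $\Phi(f)$. It
then holds for all $\varphi\in C^1_c(]0,\infty[\,\times\R^6)$, so the Vlasov
equation is also satisfied across the centre. To see this, average $\varphi$
over rotations and cut it off for $L\leq\delta$ and for $r\leq\delta$. The first
cut-off is not differentiated by $D_t$. The second one causes an error of order
$\delta^2$, since $e^\lambda a\leq1$. The other terms converge as $\delta\to0$,
because $e^\lambda|G|/E\leq e^\lambda b\hr/r+e^\mu\mu'$ is integrable in $r$ by
Lemma~\ref{hardy}.

We do not claim that the metric stays regular at $r=0$. The theorem thus decides
neither global classical existence nor cosmic censorship.

\section{Global weak solutions---proofs}

Theorem~\ref{main} rests on the following compactness property.

\begin{theorem}\label{compact}
Let $f_n$ be regular solutions on $[0,T]$ whose data converge in $\X$ to some
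$\fn\in\D$. Then a subsequence converges in $C([0,T];\X)$ to a conservative
weak solution. This solution has property (a) of Theorem~\ref{main} on $[0,T]$,
and $Z(\cdot,z)$ is the uniform limit of the characteristics $Z_n(\cdot,0,z)$
of the subsequence.
\end{theorem}

We first consider a single regular solution on $[0,T]$ with mass $M$. For
$\e>0$ put $\Lambda(\e):=\sup_{r\geq\e}\lambda(0,r)$. By $C(\e)$ we denote
constants which depend only on $\e$ and on upper bounds for $T$, $M$, and
$\Lambda(\e)$. They may change from line to line, and they never depend on
$\|\fn\|_\infty$ or on the support of $\fn$. We define
\[
\beta(t,r):=\int_r^\infty e^{2\lambda}\,\frac{\hj}{s}\,ds,\qquad
k(t,r):=\int_r^\infty\frac{b}{s^2}\Bigl(\hr-\hp+2\hq-\frac{2m}{s}\Bigr)ds .
\]

\begin{lemma}\label{bounds}
Let $h$ be one of the functions $m,\lambda,\mu,a,\beta,k$. Then on
$[0,T]\times[\e,\infty[$,
\[
|h|\leq C(\e),\qquad |h'|\leq C(\e)(1+\hr).
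\]
\end{lemma}
\prf
Given $t$ and $r\geq\e$, solve $\dot\varrho=-a(s,\varrho)$ backwards from
$\varrho(t)=r$. Then $\varrho\geq\e$ on $[0,t]$, and
\[
\frac{d}{ds}\lambda(s,\varrho(s))
=\frac b\varrho\Bigl(-\hj-\hr+\frac m\varrho\Bigr)\leq\frac1{2\e}.
\]
Hence $\lambda(t,r)\leq\Lambda(\e)+T/(2\e)$. The other bounds now follow from
the definitions, since $m\leq\int\hr\,dr=M$.
\prfe

Next we remove the un-integrated source terms from the characteristic system.
Let $\gamma:=\sqrt{1+L/r^2}$ and let $\alpha:=\mathrm{artanh}\,u$ be the radial
rapidity, so that $w=\gamma\sinh\alpha$ and $E=\gamma\cosh\alpha$. The new
momentum variable is
\[
\xi:=\alpha+\beta(t,r).
\]

\begin{lemma}\label{key}
We have $\dot\beta=a\mu'+k$, and along characteristics
\begin{equation}\label{new}
\dot r=a\tanh(\xi-\beta),\qquad \dot\xi=k+\frac{aL}{r(r^2+L)} .
\end{equation}
If a characteristic stays in $\{r\geq\e\}$ between two times $s,t\in[0,T]$,
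taken in either order, then $E(t)\leq C(\e)E(s)$ along it.
\end{lemma}
\prf
By (\ref{f3}), $e^{\lambda-\mu}\dot\lambda=-e^{2\lambda}\hj/r$. We integrate
(\ref{f4}) from $r$ to $\infty$ and obtain $\dot\beta-a\mu'=k$. Thus by
(\ref{Gdef}),
\[
D_t\beta=a\mu'+k-\frac br\,\hj u=k-\frac GE .
\]
On the other hand $\partial_w\alpha=1/E$ and
$\partial_r\alpha=uL/(r^3\gamma^2)$. Since $u^2+\gamma^2/E^2=1$,
\[
D_t\alpha=\frac GE+\frac{aL}{r^3\gamma^2}.
\]
Adding the two identities gives (\ref{new}). For $r\geq\e$ both $\dot\xi$ and
$\beta$ are bounded by $C(\e)$, so $|\alpha(t)-\alpha(s)|\leq C(\e)$. Finally,
$|\dot r|\leq1$ implies that $\gamma(t)\leq(1+T/\e)\gamma(s)$.
\prfe

The particles which approach the centre are not covered by this lemma. At time
$t$ they occupy the set
\[
B^\e(t):=\Bigl\{z\in\Omega\;\Big|\;\min_{s\in[0,T]}R(s,t,z)\leq\e\Bigr\}.
\]
The point of the next estimate is that its constant does not depend on $\e$.

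\begin{lemma}\label{centre}
For $0<\e<r_0$ and $t\in[0,T]$,
\[
\int_{B^\e(t)}Ef(t,z)\,dz\leq\frac{r_0}{2}+\frac{C(r_0)}{\log(r_0/\e)} .
\]
\end{lemma}
\prf
Let $V:=\sqrt{1+e^{-2\lambda}w^2+L/r^2}$, so that $e^{-\lambda}E\leq V\leq E$.
By (\ref{char}) and (\ref{Dt}),
\[
e^\lambda D_t(e^{-\lambda}w)=\frac{aL}{r^3E}-\frac{bE}{r}\,N,\qquad
N:=\hp-2u\hj+u^2\hr+(1-u^2)\frac mr .
\]
The first three terms of $N$ add up to
$\langle\tilde E(\tilde u-u)^2\rangle$, where the tilde marks the integration
variables. Hence $N\geq0$, and
\[
\frac12D_tV^2=-w\Bigl((1-e^{-2\lambda})\frac{aL}{r^3E}+\frac{aE}{r}\,N\Bigr).
\]
This shows that $V$ is non-increasing while a particle moves outwards and
non-decreasing while it moves inwards.

The mass in $\{r\leq r_0\}$ is less than $r_0/2$. So we consider
$z\in B^\e(t)$ with $r>r_0$ and write $R(s)$, $W(s)$, $E(s)$, $V(s)$ for the
values along $Z(s,t,z)$. Assume first that $R$ takes a value $\leq\e$ before
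time $t$, and define the compact set
\[
S:=\{s\in[0,t]\mid R(s)\leq R(s')\ \mbox{for all}\ s'\in[s,t]\}.
\]
We claim that
\begin{equation}\label{claim}
e^{-\lambda(t,r)}E(t)\leq C(r_0)\,E(s),\qquad s\in S.
\end{equation}
Let $\sigma$ be the last zero of $W$ in $[s,t]$, and let $\sigma=s$ if there is
none. Then $E(\sigma)\leq E(s)$. Indeed, if $W(\sigma)=0$, then
$E(\sigma)=\sqrt{1+L/R(\sigma)^2}$, and $R(\sigma)\geq R(s)$. If $\sigma=t$ we
are done. If $W>0$ on $]\sigma,t]$, then
\[
e^{-\lambda(t,r)}E(t)\leq V(t)\leq V(\sigma)\leq E(\sigma).
\]
If $W<0$ on $]\sigma,t]$, then $R\geq r_0$ on $[\sigma,t]$, and
Lemma~\ref{key} gives $E(t)\leq C(r_0)E(\sigma)$. This proves (\ref{claim}).

For each $\varrho\in[\e,r_0]$, the last time before $t$ at which $R=\varrho$
belongs to $S$. Hence $R(S)\supset[\e,r_0]$ and
\[
\log\frac{r_0}{\e}\leq\int_S\frac{|\dot R(s)|}{R(s)}\,ds .
\]
Together with (\ref{claim}) and $|\dot R|\leq a$ this yields
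\begin{equation}\label{path}
\log\frac{r_0}{\e}\;e^{-\lambda(t,r)}E(z)\leq
C(r_0)\int_0^T\Bigl(\frac{aE}{r}\Bigr)(s,Z(s,t,z))\,ds .
\end{equation}
If $R$ takes a value $\leq\e$ after time $t$, the same argument with the
direction of time reversed gives (\ref{path}) again. Here we use that $V$ is
non-decreasing for $W<0$. We multiply (\ref{path}) by $e^{\lambda(t,r)}f(t,z)$
and integrate over $B^\e(t)\cap\{r>r_0\}$. As the flow transports the measure
$e^\lambda f\,dz$, Lemma~\ref{hardy} bounds the right hand side by
\[
C(r_0)\int_0^T\int_0^\infty e^{\mu(s,r)}\,\frac{\hr(s,r)}{r}\,dr\,ds
\leq C(r_0)\,T,
\]
and the lemma follows.
\prfe

We now construct the solutions to which Theorem~\ref{compact} will be applied.
The bound for the outgoing null geodesic in the proof is of the type used in
\cite{AKR}.

\begin{lemma}\label{approx}
Let $\fn\in\D$ and $T,\eta>0$. There is a regular datum $h$ with
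$\|h-\fn\|\leq\eta$ whose regular solution exists on $[0,T]$.
\end{lemma}
\prf
Restricting $\fn$ to a large compact subset of $\Omega$ does not increase $m$,
and it makes the supremum of $2m/r$ less than $1$. After mollification we
obtain a function $0\leq h_0\in C^\infty_c(\Omega)$ and constants $c,r_1>0$
such that $\|h_0-\fn\|\leq\eta/2$, $h_0=0$ for $r\leq r_1$, and
$2m_{h_0}\leq(1-c)r$. Fix $\e\in\,]0,\eta/2]$ with $3\e<r_1$ and $2\e<cr_1$.
For $0<\delta<\e$ choose $0\leq h_1\in C^\infty_c(\Omega)$ with $\|h_1\|=\e$ and
with support in $\{2\e<r<2\e+\delta\}$. Then $h:=h_0+h_1$ satisfies $2m_h<r$, so
it is a regular datum, and $\|h-\fn\|\leq\eta$.

Let $[0,T^*[$ be the maximal interval of its solution, and let
$t<\min\{T,T^*\}$. Define $\varrho$ by $\dot\varrho=a(t,\varrho)$,
$\varrho(0)=2\e+\delta$. Along this curve
$\frac{d}{dt}m=a(\hr-\hj)\geq0$, so $m(t,\varrho(t))\geq\e$. Therefore
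\[
\dot\varrho\leq e^{-2\lambda(t,\varrho)}\leq\frac{\varrho-2\e}{2\e},\qquad
\varrho(t)-2\e\leq\delta\,e^{T/(2\e)} .
\]
For $r\leq2\e<\varrho(t)$, Lemma~\ref{hardy} now gives
\[
a(t,r)\leq e^{\mu(t,\varrho(t))}\leq e^{-\lambda(t,\varrho(t))}
\leq\Bigl(\frac{\delta\,e^{T/(2\e)}}{2\e}\Bigr)^{1/2}.
\]
We choose $\delta$ so small that this is at most $\e/T$. All characteristics in
the support start in $\{r>2\e\}$, so they remain in $\{r\geq\e\}$. By
Lemma~\ref{key}, $E$ is bounded on the support uniformly for
$t<\min\{T,T^*\}$. The continuation criterion implies that $T^*>T$.
\prfe

For the rest of this section $(f_n)$ is a sequence as in Theorem~\ref{compact},
and an index $n$ marks the quantities which belong to $f_n$. Subsequences are
not relabelled. The functions $m_n(0)$ converge uniformly to the mass function
of $\fn\in\D$. Hence $\sup_n\Lambda_n(\e)<\infty$ for each $\e>0$, and the
constants $C(\e)$ can be chosen independently of $n$. By Lemma~\ref{centre},
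\begin{equation}\label{omega}
\omega(\e):=\sup_n\sup_{t\in[0,T]}\int_{B_n^\e(t)}Ef_n(t,z)\,dz\to0,
\qquad\e\to0 .
\end{equation}
The flow of $f_n$ maps the sets $\Omega_n^\e(t):=\Omega\setminus B_n^\e(t)$
onto one another. Lemmas~\ref{bounds} and \ref{key} give two further
properties, valid for all $n$ and all $s,t\in[0,T]$.
\begin{itemize}
\item[(P1)]
For every compact $K\subset\Omega$ there is a compact $K'\subset\Omega$,
independent of $n,s,t$, such that $Z_n(s,t,K\cap\Omega_n^\e(t))\subset K'$.
\item[(P2)]
For measurable $h\geq0$ and $i=0,1$,
\[
\int_{\Omega_n^\e(t)}E^i\,h(Z_n(s,t,z))\,dz\leq C(\e)\int_\Omega E^i\,h\,dz .
\]
\end{itemize}

\begin{lemma}\label{split}
Let $\eta>0$. There exist $\e>0$, a function $0\leq g\in C_c(\Omega)$, and a
compact set $K\subset\Omega$ such that for all large $n$ and all $t\in[0,T]$
the function $g_n(t,z):=g(Z_n(0,t,z))$ vanishes on
$\Omega_n^\e(t)\setminus K$, and
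\begin{equation}\label{dec}
\int_{B_n^\e(t)}Ef_n(t)\,dz\leq\eta,\qquad
\int_{\Omega_n^{\e/2}(t)}E\,|f_n(t)-g_n(t)|\,dz\leq\eta .
\end{equation}
Moreover, there is $A=A(\eta)$ such that for all $n$ and $t$,
\begin{equation}\label{equi}
\int_0^\infty(\hr_n(t,r)-A)_+\,dr\leq2\eta .
\end{equation}
\end{lemma}
\prf
Choose $\e$ with $\omega(\e)\leq\eta$. Then choose $g$ with
$C(\e/2)\|\fn-g\|<\eta$, where $C(\e/2)$ is the constant in (P2). Now
(\ref{dec}) follows from (P2) with $h=|f_n(0)-g|$, and (P1) provides $K$. For
large $n$, $f_n(t)$ thus differs by at most $2\eta$ in $\X$ from a function
which is bounded by $\|g\|_\infty$ and vanishes outside $K$. This gives
(\ref{equi}). The remaining finitely many $\hr_n$ are bounded.
\prfe

\begin{lemma}\label{fields}
Along a subsequence, $\lambda_n$, $\mu_n$, $\beta_n$, and $k_n$ converge
uniformly on compact subsets of $[0,T]\times\,]0,\infty[$.
\end{lemma}
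\prf
We verify the hypotheses of the Arzel\`a-Ascoli theorem. On
$[0,T]\times[r_0,\infty[$ these functions and $m_n$ are uniformly bounded. By
Lemma~\ref{bounds} and (\ref{equi}) they have a common modulus of continuity
$\varpi$ with respect to $r$. For $h_n=m_n,\lambda_n,\beta_n$ we also have
$|\dot h_n|\leq C(r_0)(1+\hr_n)$, by (\ref{Dt}), (\ref{f3}), and
Lemma~\ref{key}. Averaging over $[r,r+\delta]$ with $\delta\leq1$ we find
\[
|h_n(t,r)-h_n(t',r)|\leq2\varpi(\delta)+C(r_0)\,|t-t'|/\delta ,
\]
so these three sequences are equicontinuous.

Next let $\psi_n$ be uniformly bounded on $[0,T]\times\Omega$ and
equicontinuous on compact subsets. We claim that the functions
\begin{equation}\label{mom}
t\mapsto\int_\Omega\psi_n(t,z)\,Ef_n(t,z)\,dz
\end{equation}
are equicontinuous. For large $n$, by (\ref{dec}) and a change of variables,
they differ by at most $2\eta\sup|\psi_n|$ from
\[
\int_{\Omega_n^\e(0)}\bigl(\psi_nEe^{-\lambda_n}\bigr)(t,Z_n(t,0,z))\,
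e^{\lambda_n(0,r)}g(z)\,dz .
\]
The characteristics which contribute here stay in a fixed compact set. Along
them $r$ and $\xi$ are uniformly Lipschitz in $t$ by (\ref{new}), and hence
$w=\gamma\sinh(\xi-\beta_n)$ is equicontinuous. As $\eta$ is arbitrary, the
claim follows.

Now fix $r_0>0$. In the formula (\ref{metric}) for $\mu_n(t,r_0)$, the term
with $m_n$ is equicontinuous in $t$, because its integrand is equicontinuous and
bounded by $C(r_0)/s^2$. In the term with $\hp_n$ we replace the indicator
function of $[r_0,\infty[$ by a continuous cut-off $\zeta$. By (\ref{equi})
this can be done with an arbitrarily small error, uniformly in $n$ and $t$. The
result has the form (\ref{mom}) with $\psi_n=\zeta e^{2\lambda_n}u^2/r$. Hence
$\mu_n$ is equicontinuous, and so is $b_n$. The same reasoning then applies to
$k_n$, with $\psi_n=\zeta b_nr^{-2}(1-u^2+L/(rE)^2)$.
\prfe

From now on we work with this subsequence.

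\begin{lemma}\label{flows}
For all $\e,\kappa>0$ and every compact $K\subset\Omega$,
\[
\sup_{t\in[0,T]}\meas\Bigl\{z\in K\cap\Omega_n^\e(t)\;\Big|\;
\max_{s\in[0,T]}|Z_n(s,t,z)-Z_l(s,t,z)|>\kappa\Bigr\}\to0
\]
as $n,l\to\infty$.
\end{lemma}
\prf
In this proof $C$ may depend on $\e$ and $K$. Let $z\in K\cap\Omega_n^\e(t)$,
and let $Y_n(s)=(R_n,\xi_n)(s)$ and $Y_l(s)$ be the two characteristics through
$(t,z)$, each written in its own variables $(r,\xi)$. Denote the right hand
side of (\ref{new}) for $f_n$ by $F_n$. Put $J:=[\e/2,\max_Kr+T]$ and
\[
d:=\sup|F_n-F_l|+\sup|\beta_n-\beta_l|,
\]
where the suprema extend over $s\in[0,T]$, $r\in J$, and all $\xi$ and $L$. By
Lemma~\ref{fields}, $d\to0$ as $n,l\to\infty$. The Lipschitz function
\[
\Delta(s):=\min\{|Y_n(s)-Y_l(s)|,\,\e/2\}
\]
satisfies $\Delta(t)\leq d$, and $\dot\Delta=0$ almost everywhere on
$\{\Delta=\e/2\}$. Where $\Delta<\e/2$, both $R_n$ and $R_l$ lie in $J$, and by
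Lemma~\ref{bounds},
\[
|\dot\Delta|\leq d+C\Delta
+C\,\Bigl|\int_{R_n(s)}^{R_l(s)}\hr_n(s,\varrho)\,d\varrho\Bigr| .
\]
Let $\eta>0$, let $A$ be as in (\ref{equi}), and let $0<\delta\leq1/2$. In the
last integral $\hr_n\leq A+(\hr_n-A)_+$ and $|\varrho-R_n(s)|\leq\Delta(s)$. We
divide by $\delta+\Delta$ and integrate in time to obtain
\[
\max_s\log\Bigl(1+\frac{\Delta(s)}{\delta}\Bigr)\leq
C\Bigl(\frac d\delta+1+A\Bigr)
+C\int_0^T\!\!\int_J\frac{(\hr_n(s,\varrho)-A)_+}{\delta+|\varrho-R_n(s)|}
\,d\varrho\,ds .
\]
By (P1) and (P2),
\[
\int_{K\cap\Omega_n^\e(t)}\frac{dz}{\delta+|\varrho-R_n(s,t,z)|}
\leq C\int_{K'}\frac{dz}{\delta+|\varrho-r|}\leq C\log\frac1\delta .
\]
For $0<\kappa<\e/2$, Chebyshev's inequality and (\ref{equi}) therefore give
\[
\meas\bigl\{z\in K\cap\Omega_n^\e(t)\mid\max_s\Delta(s)>\kappa\bigr\}
\leq C\,\frac{d/\delta+1+A+\eta\log(1/\delta)}{\log(1+\kappa/\delta)},
\]
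with $C$ independent of $t,n,l,\eta,\delta$. We let first $n,l\to\infty$, then
$\delta\to0$, and then $\eta\to0$. This proves the assertion for $Y$ in place
of $Z$. It carries over to $Z$, since $W_n=\gamma\sinh(\xi_n-\beta_n)$, the
values $\xi_n$ under consideration are uniformly bounded, and $\beta_n$
converges uniformly on $[0,T]\times J$.
\prfe

We can now put the pieces together.

\smallskip\noindent
{\bf Proof of Theorem~\ref{compact}.}
\emph{Step 1: Strong convergence.}
Given $\eta>0$, take $\e$, $g$, $K$ from Lemma~\ref{split}. Choose
$\kappa<\e/2$ such that $|g(z)-g(z')|\int_KE\,dz\leq\eta$ whenever
$|z-z'|\leq\kappa$. For $t\in[0,T]$ and large $n,l$ let
\[
H:=\Bigl\{z\in K\cap\Omega_n^\e(t)\;\Big|\;
\max_s|Z_n(s,t,z)-Z_l(s,t,z)|\leq\kappa\Bigr\}.
\]
Then $H\subset\Omega_l^{\e/2}(t)$. Using (\ref{dec}) for both indices we get
\[
\int_HE\,|f_n(t)-f_l(t)|\,dz\leq2\eta+\int_HE\,|g_n(t)-g_l(t)|\,dz\leq3\eta .
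\]
On the complement we use $(f_n-f_l)_+\leq f_n$ and
\[
\int_{\Omega\setminus H}Ef_n(t)\,dz\leq2\eta
+\|g\|_\infty\,\max_KE\;\meas\bigl((K\cap\Omega_n^\e(t))\setminus H\bigr).
\]
By Lemma~\ref{flows},
$\limsup_{n,l\to\infty}\sup_t\|(f_n(t)-f_l(t))_+\|\leq5\eta$. Since $n$ and $l$
can be exchanged, $(f_n)$ is a Cauchy sequence in $C([0,T];\X)$.

Its limit $f$ is non-negative and has constant mass, and $m_n\to m$ uniformly.
The bound on $\lambda_n$ in Lemma~\ref{bounds} implies that $2m<r$, so
$f\in C([0,T];\D)$. The source terms $\hr_n,\hj_n,\hp_n,\hq_n$ converge in
$C([0,T];L^1(]0,\infty[))$. Hence $\lambda_n$ and $\mu_n$ converge locally
uniformly to the metric coefficients of $f$, and $\lambda_n'$, $\mu_n'$,
$\dot\lambda_n$, $G_n$ converge in $L^1_{\rm loc}$. For bounded continuous
$\Phi$ the functions $\Phi(f_n)$ are uniformly bounded and converge to
$\Phi(f)$ locally in measure. We can thus pass to the limit in (\ref{f3}),
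(\ref{f4}), and (\ref{ren}), and $f$ is a weak solution.

\emph{Step 2: The limiting trajectories.}
Let $\Omega_+:=\{\fn>0\}$. For compact $K\subset\Omega$ and $c>0$ put
$K_c:=K\cap\{\fn\geq c\}$. Then
\[
c\;\meas(K_c\cap B_n^\e(0))\leq\omega(\e)+\|f_n(0)-\fn\| .
\]
By (\ref{omega}) and Lemma~\ref{flows}, the maps $z\mapsto Z_n(\cdot,0,z)$ with
values in $C([0,T];\R^3)$ form a Cauchy sequence in measure on each $K_c$. After
passing to a further subsequence, $f_n(0)\to\fn$ almost everywhere, and for
almost every $z\in\Omega_+$ the curves $Z_n(\cdot,0,z)$ converge uniformly to a
curve $Z(\cdot,z)=(R,W,L)(\cdot,z)$. By Fatou's lemma,
\[
c\;\meas\Bigl\{z\in K_c\;\Big|\;\min_sR(s,z)<\e\Bigr\}\leq\omega(\e).
\]
Hence $Z(\cdot,z)$ takes its values in $\Omega$ for almost every $z\in\Omega_+$.

\emph{Step 3: Transport.}
Fix $t$ and $0\leq\psi\in C_c(\Omega\times\,]0,\infty[)$, and set
$\psi(z,0):=0$. Then
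\[
\int_\Omega\psi(Z_n(t,0,z),f_n(0,z))\,e^{\lambda_n(0)}dz
=\int_\Omega\psi(z,f_n(t,z))\,e^{\lambda_n(t)}dz .
\]
We claim that in the limit
\begin{equation}\label{transport}
\int_{\Omega_+}\psi(Z(t,z),\fn(z))\,e^{\lambda(0)}dz
=\int_\Omega\psi(z,f(t,z))\,e^{\lambda(t)}dz .
\end{equation}
The right hand sides converge by Step~1, and Fatou's lemma gives ``$\leq$''. For
the converse, note that $\psi(z,\sigma)\leq C\sigma$. On the left, the set
$B_n^\e(0)$ thus contributes
\[
\int_{B_n^\e(t)}\psi(z,f_n(t,z))\,e^{\lambda_n(t)}dz\leq C\omega(\e),
\]
where $C$ depends on $\psi$ but not on $\e$ or $n$. By (P1), all other points
at which the integrand is non-zero lie in a compact set which does not depend
on $n$. On this set dominated convergence applies, and $\e\to0$ gives
``$\geq$''.

Both sides of (\ref{transport}) define Radon measures on
$\Omega\times\,]0,\infty[$, so the identity extends to all Borel functions
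$\psi\geq0$. The choice $\psi(z,\sigma)=\Phi(\sigma)$ shows that $f$ is
conservative. The choice $\psi(z,\sigma)=\varphi(z)\sigma$ shows that
$Z(t,\cdot)$ sends $e^{\lambda(0)}\fn\,dz$ to $e^{\lambda(t)}f(t)\,dz$. The
indicator function of $\{\sigma\neq f(t,z)\}$ shows that $f(t,Z(t,z))=\fn(z)$
almost everywhere on $\Omega_+$. Finally, $\psi(z,\sigma)=\varphi(z)$ shows that
the image of Lebesgue measure on $\Omega_+$ under $Z(t,\cdot)$ is bounded by
$e^{\lambda(t)}dz$.

\emph{Step 4: The characteristic system.}
In the integrated form of (\ref{char}) all terms except the one with $G_n$
converge uniformly. For compact $K\subset\Omega$ let $H_K$ be the set of those
$z\in\Omega_+$ for which $Z_n(s,0,z)\in K$ for all $n$ and $s$. By Step~2,
countably many such sets cover almost all of $\Omega_+$. The images of Lebesgue
measure on $H_K$ under $Z_n(s,0,\cdot)$ and under $Z(s,\cdot)$ are carried by
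$K$ and have densities bounded by a constant $C=C_K$. Hence for every
continuous $\tilde G$,
\[
\limsup_{n\to\infty}\int_0^T\!\!\int_{H_K}
|G_n(s,Z_n(s,0,z))-G(s,Z(s,z))|\,dz\,ds
\leq2C\,\|G-\tilde G\|_{L^1([0,T]\times K)} .
\]
The right hand side can be made arbitrarily small. So $Z(\cdot,z)$ solves the
integrated form of (\ref{char}) for almost every $z\in\Omega_+$.
\prfe

\noindent
{\bf Proof of Theorem~\ref{main}.}
By Lemma~\ref{approx} there are regular solutions $f_n$ on $[0,n]$ with
$\|f_n(0)-\fn\|\leq1/n$. We apply Theorem~\ref{compact} for $T=1,2,\ldots$ and
pass to the diagonal subsequence. This gives a conservative weak solution on
$[0,\infty[$ with properties (a) and (b). Part (c) is a special case of
Theorem~\ref{unique} below.
\prfe

\section{Uniqueness}

The regular solutions constructed in Lemma~\ref{approx} contain a strongly
gravitating shell near the centre, even if $\fn$ is smooth. It is therefore
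not obvious that their limit is the classical solution. The next theorem shows
that the conservation laws alone force this.

\begin{theorem}\label{unique}
Let $\bar f$ be a regular solution on $[0,T]$, and let $f$ be a conservative
weak solution on $[0,T]$ with $f(0)=\bar f(0)$. Then $f=\bar f$.
\end{theorem}

Let $M$ be the common mass, and suppose that $r\leq r_1$ and $E\leq P_0$ on the
support of $\bar f$. Conservation of the Casimir functionals implies that
$f\leq\|\bar f(0)\|_\infty$. By (\ref{f3}), $\dot m+m'=\hr-a\hj\geq0$, so
$m(t,r_1+t)\geq M$. Thus $f$ vanishes for $r>r_2:=r_1+T$. Since $f$ is bounded,
(\ref{ren}) gives
\begin{equation}\label{test}
\frac{d}{dt}\int_\Omega e^\lambda h\,\varphi\,dz
=\int_\Omega e^\lambda h\,D_t\varphi\,dz\qquad\mbox{for}\ h=f\ \mbox{and}\ h=1,
\end{equation}
if $\varphi$ is $C^1$ with compact support in $[0,T]\times\Omega$. The function
$\lambda$ is continuous and belongs to $W^{1,1}_{\rm loc}$, and its derivatives
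enter $D_t\lambda$ with bounded coefficients. By mollifying it in $(t,r)$ we see
that $\varphi=e^{-\lambda}\psi$ is admissible for such $\psi$. Hence
\begin{equation}\label{test2}
\frac{d}{dt}\int_\Omega\psi f\,dz=\int_\Omega(D_t\psi-\psi D_t\lambda)f\,dz .
\end{equation}
The test functions below are bounded, and $E$ is bounded on their support, but
they do not vanish near $r=0$ or $L=0$. As in the remark in Section~2, cut-offs
there can be removed, with an error of order $\delta^2$ from the centre. The
force terms are dominated by $C(\hr/r+m/r^2)$, which is integrable over
$\{E\leq4P_0,\ r\leq r_2\}$.

We first show that $f$ cannot create fast particles instantaneously.

\begin{lemma}\label{support}
There is $\tau>0$ with the following property. If $f(t_0)=\bar f(t_0)$, then
$f(t)$ vanishes for $E>4P_0$ whenever $t_0\leq t\leq\min\{t_0+\tau,T\}$.
\end{lemma}
\prf
Fix a smooth non-increasing function $\chi$ with $\chi=1$ on $]-\infty,1]$ and
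$\chi=0$ on $[2,\infty[$. Let $P(t)=P_0e^{\nu(t-t_0)}$ and $\tau=(\log2)/\nu$,
with $\nu>0$ to be chosen, so that $P\leq2P_0$. We evaluate $\chi$ and $\chi'$
at $E/P(t)$ and put
\[
\hr_1:=\langle E\chi\rangle,\qquad\hr_2:=\hr-\hr_1,\qquad
y(t):=\int_0^\infty\hr_2\,dr=M-\int_\Omega E\chi f\,dz .
\]
The last equality is the conservation of mass. We have $y(t_0)=0$ and
$\hr_1\leq C_0r^2$, where $C_0$ depends only on $P_0$ and
$\|\bar f(0)\|_\infty$. By (\ref{Dt}),
\[
D_tE-ED_t\lambda=\frac{bE}{r}\,\langle\tilde E\,Q(u,\tilde u)\rangle,\qquad
Q(u,\tilde u):=(\tilde u-u)(1-u\tilde u).
\]
Thus (\ref{test2}) with $\psi=E\chi$ reads
\[
-\dot y=\int_\Omega\frac{bE\chi}{r}\,\langle\tilde EQ\rangle\,f\,dz
+\int_\Omega\frac{E^2}{P}\,\chi'\,\Bigl(\frac{uG}{E}-\nu\Bigr)f\,dz .
\]
As $Q$ is antisymmetric, $\tilde E$ can be replaced by $\tilde E(1-\tilde\chi)$
in the first integral. Its modulus is therefore at most
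\[
4\int_0^{r_2}\frac{\hr_1\hr_2}{r}\,dr\leq4C_0r_2\,y .
\]
For the second integral we use that for $r\leq r_2$,
\[
\frac{|G|}{E}\leq\frac{2\hr}{r}+\frac m{r^2}
\leq3C_0r_2+\frac{2\hr_2}{r}+\frac{y}{r^2},
\]
and choose $\nu:=3C_0r_2$. Since $\chi'\leq0$ and
$\langle E^2|\chi'|\rangle\leq Cr^2$, this integral is bounded from below by
\[
-C\int_0^{r_2}(r\hr_2+y)\,dr\geq-Cy .
\]
Hence $\dot y\leq Cy$, and $y$ vanishes by Gronwall's lemma.
\prfe

\noindent
{\bf Proof of Theorem~\ref{unique}.}
Since $\tau$ does not depend on $t_0$, it suffices to show that
$f(t_0)=\bar f(t_0)$ implies $f=\bar f$ on the interval of
Lemma~\ref{support}. There $\rho$ is bounded, so $m\leq Cr^3$. Together with
the continuity of $f$ in $\D$ this shows that $\lambda$ is bounded. We apply
(\ref{test}) with $h=f$, $\varphi=\bar f$ and with $h=1$, $\varphi=\bar f^2$. As
$\int e^\lambda f^2dz$ is constant, we obtain
\begin{equation}\label{rel}
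\frac{d}{dt}\int_\Omega e^\lambda(f-\bar f)^2dz
=-2\int_\Omega e^\lambda(f-\bar f)\,D_t\bar f\,dz .
\end{equation}
Marking the quantities which belong to $\bar f$ by a bar, we have
\[
D_t\bar f=(a-\bar a)\,\frac vE\cdot\partial_x\bar f
+(G-\bar G)\,\frac xr\cdot\partial_v\bar f .
\]
Let $d(t):=\|f(t)-\bar f(t)\|_{L^2(\Omega)}$. The momenta are bounded, so
$\rho-\bar\rho$, $\jmath-\bar\jmath$, and $p-\bar p$ are bounded by $Cd$ in
$L^2(\R^3)$. The Cauchy-Schwarz inequality gives
\[
|m-\bar m|\leq Cd\,\min\{r,r_2\}^{3/2},\qquad
\int_0^{r_2}r\,|p-\bar p|\,dr\leq Cd .
\]
By (\ref{metric}), $|\lambda-\bar\lambda|+|\mu-\bar\mu|\leq Cd$. On the support
of $\bar f$ it follows that
\[
|a-\bar a|+|G-\bar G|\leq
C\bigl(d+r^{-1/2}d+r|\jmath-\bar\jmath|+r|p-\bar p|\bigr).
\]
Hence $\|D_t\bar f\|_{L^2(\Omega)}\leq Cd$. Now (\ref{rel}) and Gronwall's lemma
imply that $d=0$.
\prfe

We do not know whether conservative weak solutions are unique for all data.
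However, a category argument of the kind introduced by Orlicz \cite{O} for
ordinary differential equations shows that for generic data the choice of the
approximating sequence is irrelevant. We call a weak solution on $[0,\infty[$
\emph{approximable} if it has property (b) of Theorem~\ref{main}.

\begin{theorem}\label{generic}
The space $\D$ is a Baire space, and it contains a dense $G_\delta$ set
$\mathcal G$ with the following property. Each $\fn\in\mathcal G$ launches
exactly one approximable solution $f$. If $f_n$ are approximable solutions with
$f_n(0)\to\fn$, then $f_n\to f$ in $C([0,T];\X)$ for every $T>0$.
\end{theorem}
\prf
For $i\in\N$ the condition that $2m<r$ on $[1/i,\infty[$ is open in the closed
cone of non-negative functions in $\X$. So $\D$ is a $G_\delta$ subset of a
complete metric space and hence a Baire space. For $T,i\in\N$ let $U_{T,i}$ be
the union of all open sets $U\subset\D$ such that any two regular solutions on
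$[0,T]$ with data in $U$ have distance at most $1/i$ in $C([0,T];\X)$. By
Theorems~\ref{compact} and \ref{unique}, $U_{T,i}$ contains every regular datum
whose regular solution exists on $[0,T]$. By Lemma~\ref{approx} the open set
$U_{T,i}$ is therefore dense. If $U$ is as above, then any two approximable
solutions with data in $U$ also have distance at most $1/i$ on $[0,T]$. Hence
$\mathcal G:=\bigcap_{T,i}U_{T,i}$ has the stated property.
\prfe

\end{document}
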